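\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\newcommand{\calO}{\mathcal{O}}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\frakm}{\mathfrak{m}}
\newcommand{\fraka}{\mathfrak{a}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Cr}{Cr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ed}{ed}
\DeclareMathOperator{\rdim}{rdim}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Val}{Val}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Soc}{Soc}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\divi}{div}

\begin{document}
\title[Essential dimension of finite subgroups of Cremona groups]{On the essential dimension of finite subgroups of Cremona groups over a field of characteristic $0$}
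\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, over any field of characteristic $0$, the largest essential dimension of a finite subgroup of the Cremona group of rank $n$ grows exponentially with $n$: it lies between $2^{n-1}$ and $\frac76\cdot 49^n$. We also prove that these subgroups have faithful linear representations over the ground field of dimension bounded in terms of $n$ alone.
\end{abstract}

\maketitle

\section{Introduction}
Let $k$ be a field of characteristic $0$. A finite group $G$ of essential dimension $\ed_k(G)=n$ acts faithfully on a unirational variety of dimension $n$. In the opposite direction, a finite subgroup of the Cremona group $\Cr_n(k)$ can have essential dimension exponential in $n$, as extraspecial groups show (see \cite[\S 5]{Do}; this survey compares the two invariants on many examples). Upper bounds have been obtained through the smallest dimension $\rdim_k(G)\ge \ed_k(G)$ of a faithful representation over $k$. Duncan, Heath and Urech \cite{DHU} study the supremum $c_n(k)$ of $\rdim_k(G)$ over the finite subgroups of $\Cr_n(k)$. They compute it for $n\le 2$ and show that $c_n(k)\ge 2^n$. From the Jordan property \cite{PS}, which rests on the boundedness of Fano varieties \cite{Bi}, they deduce that $c_n(k)$ is finite if $k$ is finitely generated or contains all roots of unity. This gives no explicit bound for general $n$, and it leaves open the finiteness over other fields.

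Our Main Theorem determines the order of growth of the essential dimension.

\begin{theorem}\label{main}
Let $k$ be a field of characteristic $0$, and let $G$ be a finite group of birational automorphisms of a geometrically rationally connected variety of dimension $n$ over $k$. Then
$$\ed_k(G)\le \tfrac76\cdot 49^n.$$
\end{theorem}

The group $\Cr_n(k)$ contains a finite subgroup of essential dimension $2^{n-1}$ (Example \ref{extraspecial}), so no subexponential bound is possible. The proof uses neither the boundedness of Fano varieties nor the classification of finite simple groups. Its main step is the construction of a $G$-invariant fibration whose generic fibre maps birationally into a projective space of dimension less than $7^n$.

In the last section we also settle the finiteness problem: $c_n(k)$ is bounded by an explicit function of $n$, the same for all fields of characteristic $0$.

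\section{Minimizing valuations}\label{valuations}
In this section and the next one, $k$ is an uncountable algebraically closed field of characteristic $0$. Let $Y$ be a smooth projective variety of dimension $n\ge 1$ and $L$ a line bundle on $Y$. Let $W\subset H^0(Y,L)$ be a base-point-free subspace of dimension $m$ which defines a birational map onto its image. We fix a number $\epsilon>2$ such that
$$(\epsilon+1)^{\epsilon+1}/\epsilon^{\epsilon}<7,$$
for example $\epsilon=2.05$.

We will attach to every point $x\in Y$ a subspace $W_x\subset W$ in a canonical way. The tools are borrowed from the theory of K-stability. Divisors of basis type were introduced in \cite{FO}, bases adapted to two filtrations are used in \cite{AZ}, and our functional is a finite-dimensional analogue of the one in \cite{HL}. The idea of deducing convexity from the summation formula for multiplier ideals is due to Xu and Zhuang \cite{XZ}.

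Let $\Val_x$ be the set of quasi-monomial valuations on $Y$, including the trivial one, whose center contains the closed point $x$. We denote by $A(v)$ the log discrepancy of $v$ (see \cite{JM}). For a basis $s=(s_1,\ldots,s_m)$ of $W$ put
$$\Psi(v,s)=\epsilon A(v)+\log\sum_{i=1}^m e^{-v(s_i)},\qquad
\mu(x)=\inf_{v\in \Val_x,\ s}\Psi(v,s).$$
Since $W$ has no base points, $\min_i v(s_i)=0$. A basis is \emph{adapted} to $v$ if each subspace $\{f\in W: v(f)\ge t\}$ is spanned by a part of it. For fixed $v$, the bases minimizing $\Psi(v,s)$ are exactly the adapted ones. Any two valuations have a common adapted basis. We call $v\in\Val_x$ a \emph{minimizer at $x$} if $\Psi(v,s)=\mu(x)$ for some $s$.

\begin{lemma}\label{exist}
There is a minimizer at every point $x$, and $e^{\mu(x)}<7^n$. The function $\mu$ is constructible. So is the set of pairs $(x,\{f\in W:v(f)>0\})$, where $v$ is a minimizer at $x$, in the product of $Y$ and the union of the Grassmannians of $W$.
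\end{lemma}

\begin{proof}
Fix $(x,s)$ and take a log resolution of $\sum\divi(s_i)$, with simple normal crossing divisor $\sum E_j$. For $v\in\Val_x$ put $t_j=v(E_j)$. The intersection of those $E_j$ for which $t_j>0$ meets the fibre over $x$, and by \cite[\S 5]{JM}
$$v(s_i)=\sum_j t_j\ord_{E_j}(s_i),\qquad A(v)\ge \sum_j t_jA(\ord_{E_j}).$$
Conversely, any $t_j\ge 0$ satisfying this intersection condition come from a monomial valuation in $\Val_x$, for which the inequality is an equality. So minimizing $\Psi(\cdot,s)$ amounts to minimizing a continuous function of $(t_j)$ on a finite union of closed orthants. This function is at least $\epsilon\sum t_j$, hence attains its minimum.

By generic smoothness and Noetherian induction, the variety of pairs $(x,s)$ has a finite stratification such that the resolutions can be chosen in a family over a finite \'etale cover of each stratum. Refining it, we may assume that the numbers $\ord_{E_j}(s_i)$, $A(\ord_{E_j})$ and the set of orthants are constant in each family. Then the minimum of $\Psi(\cdot,s)$, and the sets $\{i:v(s_i)>0\}$ which occur at the minimum, depend only on the stratum. This gives the existence of minimizers and both constructibility assertions.

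Finally, take $v=t\ord_x$, so that $A(v)=nt$. An adapted basis has at most $\binom{n+j-1}{j}$ members of order $j$ at $x$. Hence $e^{\mu(x)}\le \bigl(e^{\epsilon t}/(1-e^{-t})\bigr)^n$. It remains to put $e^{-t}=\epsilon/(\epsilon+1)$.
\end{proof}

We will use the summation formula \cite{JoM}: for nonzero ideal sheaves $\fraka_i$ on a smooth variety and $c>0$,
$$\calJ\bigl((\fraka_1+\ldots+\fraka_r)^c\bigr)=\sum_{c_1+\ldots+c_r=c,\ c_i\ge 0}\calJ(\fraka_1^{c_1}\cdots\fraka_r^{c_r}).$$

\begin{lemma}\label{convex}
Let $v,w\in\Val_x$ and let $s$ be a basis of $W$. For $0\le u\le 1$,
$$\mu(x)\le \phi(u):=\epsilon\bigl((1-u)A(v)+uA(w)\bigr)+\log\sum_i e^{-(1-u)v(s_i)-uw(s_i)}.$$
\end{lemma}

\begin{proof}
Put $a=(1-u)A(v)+uA(w)$, $\lambda_i=(1-u)v(s_i)+uw(s_i)$ and $D_i=\divi(s_i)$. If all $\lambda_i$ are zero, use the trivial valuation. Otherwise $a>0$. For a positive integer $M$ consider the ideal
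$$\fraka=\sum_{\lambda_i>0}\calO_Y(-m_iD_i),\qquad m_i=\lceil M/\lambda_i\rceil.$$
Let $\Delta=\sum_{\lambda_i>0} c_im_iD_i$ with $c_i\ge 0$ and $\sum c_i=a/M$. Then
$$(1-u)v(\Delta)+uw(\Delta)=\sum c_im_i\lambda_i\ge a,$$
so $(Y,\Delta)$ is not klt at $x$. By the summation formula, $\calJ(\fraka^{a/M})$ is nontrivial at $x$. Thus there is a prime divisor $E$ over $Y$, with center containing $x$, such that $A(\ord_E)\le \frac aM\ord_E(\fraka)$. The valuation $v'=\frac{M}{\ord_E(\fraka)}\ord_E$ satisfies $A(v')\le a$, and $v'(s_i)\ge M/m_i$ whenever $\lambda_i>0$. Now let $M\to\infty$ in the inequality $\mu(x)\le\Psi(v',s)$.
\end{proof}

\begin{corollary}\label{unique}
Let $v$ be a minimizer at $x$.
\begin{itemize}
\item[(i)] The subspace $W_x=\{f\in W:v(f)>0\}$ does not depend on $v$. Its elements vanish at $x$, and $\dim W/W_x<7^n$.
\item[(ii)] Let $s$ be adapted to $v$, and put
$$p_i=\frac{e^{-v(s_i)}}{\sum_j e^{-v(s_j)}},\qquad \Delta=\frac1\epsilon\sum_i p_i\divi(s_i).$$
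Then $(Y,\Delta)$ is log canonical at $x$, and $v(\Delta)=A(v)$.
\end{itemize}
\end{corollary}

\begin{proof}
(i) Let $w$ be another minimizer and $s$ a common adapted basis. The function $\phi$ is convex, it is at least $\mu(x)$, and $\phi(0)=\phi(1)=\mu(x)$. So it is constant. The vanishing of $\phi''$ means that $w(s_i)-v(s_i)$ does not depend on $i$. Since $\min v(s_i)=\min w(s_i)=0$, we get $v(s_i)=w(s_i)$ for all $i$. The elements of $W_x$ vanish on the center of $v$, and
$$\dim W/W_x=\#\{i:v(s_i)=0\}\le\sum_i e^{-v(s_i)}\le e^{\mu(x)}<7^n.$$

(ii) Let $w\in\Val_x$. Choose a basis $s'$ adapted to $v$ and $w$, numbered so that $v(s_i')=v(s_i)$. For this basis Lemma \ref{convex} gives $\phi'(0)\ge 0$, that is,
$$\epsilon A(w)-\sum p_iw(s_i')\ \ge\ \epsilon A(v)-\sum p_iv(s_i).$$
Taking $w=0$ and $w=2v$, we see that the right-hand side is zero, so $v(\Delta)=A(v)$. Now fix $t$. The $s_i$ with $v(s_i)=t$ give a basis of the quotient $\{v\ge t\}/\{v>t\}$. So do the corresponding $s_i'$, and the numbers $w(s_i')$ are the jumps of the filtration induced by $w$ on this quotient. Hence the sum of $w(s_i)$ over these indices does not exceed the sum of $w(s_i')$. As $p_i$ depends only on $v(s_i)$, we obtain $\epsilon w(\Delta)\le\sum p_iw(s_i')\le\epsilon A(w)$.
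\end{proof}

The assignment $x\mapsto W_x$ has a constructible graph. Since the characteristic is $0$, it coincides on a dense open set with a rational map $\gamma$ from $Y$ to a Grassmannian of $W$.

\section{Adjoint linear systems}
We keep the same notation. The passage from jets modulo Frobenius powers to adjoint linear systems in the next proof follows the idea of Musta\c{t}\u{a} and Schwede \cite{MS}. We give a direct argument because $L$ need not be ample.

Recall two facts about characteristic $p$. Here $q$ is a power of $p$, and $\frakm^{[q]}$ is the ideal generated by the $q$-th powers of the elements of the maximal ideal $\frakm$ of a smooth point.
\begin{itemize}
\item[(a)] Suppose that the $c_i\ge 0$ are rational and $\sum c_i\divi(f_i)$ is klt at a smooth point in characteristic $0$. Then in a general reduction to positive characteristic $\prod f_i^{\lceil c_iq\rceil}\notin\frakm^{[q]}$ for all large $q$ (see \cite[Theorem 6.8]{HY}).
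\item[(b)] If $f\notin\frakm^{[q]}$, then $\frac1q\divi(f)$ is log canonical at the point (Fedder's criterion and \cite[Theorem 3.3]{HW}).
\end{itemize}

\begin{theorem}\label{adjoint}
If $\gamma$ is generically finite onto its image, then $|K_Y+L|$ defines a birational map onto its image.
\end{theorem}

\begin{proof}
Dividing by a nonzero section, we identify $W$ with a space of rational functions such that $1\in W\subset H^0(Y,\calO_Y(D))$, where $D\in|L|$. Choose a transcendence basis $u_1,\ldots,u_n\in W$ of $k(Y)$. Let $W^t$ be the span of the products of $t$ elements of $W$. All these data are defined over a finitely generated subring $R\subset k$.

Let $U\subset Y$ be a dense open set on which $\mu$ is constant and $x\mapsto W_x$ is a morphism with finite fibres. Since $k$ is uncountable, we can choose a point $x\in U$ which is generic over $R$. Let $v$ be a minimizer at $x$. It is also a minimizer at every point $y\in U$ of its center, hence $W_y=W_x$ for such $y$. Therefore the center of $v$ is $\{x\}$, and $v(\frakm_x)>0$.

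Fix $\eta>0$ with $\frac1\epsilon+\eta<\frac12$. In the notation of Corollary \ref{unique}(ii), choose positive rational numbers $c_i$ slightly smaller than $p_i/\epsilon$, and put $\Delta'=\sum c_i\divi(s_i)$. Then $(Y,\Delta')$ is klt at $x$, but $v(\Delta')+\eta v(\frakm_x)>A(v)$. So there is a prime divisor $E$ over $Y$ with center $\{x\}$ such that
\begin{equation}\label{notlc}
\ord_E(\Delta')+\eta\ord_E(\frakm_x)>A(\ord_E).
\end{equation}

Let $R'\supset R$ be a finitely generated subring of $k$ over which $x$, the $s_i$ and $E$ are defined. After localizing $R'$, we may assume that (a) holds at all its closed points and that \eqref{notlc} holds in all geometric fibres. The point $x$ defines a dominant morphism $\Spec R'\to Y_R$.

Take a general closed point of $\Spec R$, and let $\kappa$ be the algebraic closure of its residue field, of characteristic $p$. We use the same letters for the reductions to $\kappa$, and we put $K=\kappa(Y)$. The space $W$ generates $K$, and the monomials $u^I$ with $0\le I_j\le q-1$ form a basis of $K$ over $K^q$. Some component of $\Spec (R'\otimes_R\kappa)$ dominates $Y$. Its geometric generic point gives a point $x\in Y(\Omega)$ which corresponds to a $\kappa$-embedding $\sigma$ of $K$ in an algebraically closed field $\Omega$. The maximal ideal $\frakm$ of $\calO_{Y_\Omega,x}$ is generated by the elements $u_j-\sigma(u_j)\in\Omega\otimes_\kappa W$, and
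$$\calO_{Y_\Omega,x}/\frakm^{[q]}=\Omega\otimes_{\sigma,K^q}K.$$

We claim that, for large $q$, there is an integer $t$ such that
\begin{equation}\label{span}
2t+2n+1\le q,\qquad W^t \text{ spans } K \text{ over } K^q.
\end{equation}
The condition in (a) is open in families, so $f=\prod s_i^{\lceil c_iq\rceil}\notin\frakm^{[q]}$ at our point $x$ for all large $q$. Let $g$ be a monomial in the $u_j-\sigma(u_j)$ of the largest degree $\nu$ such that $fg\notin\frakm^{[q]}$. By (b) and \eqref{notlc}, we have $\nu<\eta q$. Thus $fg\in\Omega\otimes W^t$ with $t\le(\frac1\epsilon+\eta)q+m$, and the inequality in \eqref{span} holds for large $q$. By maximality, $fg$ is annihilated by $\frakm$ modulo $\frakm^{[q]}$. So its class is a nonzero multiple of
$$\prod_j(u_j-\sigma(u_j))^{q-1}=\sum_I\sigma(u^{I^*})\otimes u^I,\qquad I^*_j=q-1-I_j.$$
If a $K^q$-linear function $\lambda:K\to K^q$ vanishes on $W^t$, its $\Omega$-linear extension vanishes on this element. This means that $\sum_I u^{I^*}\lambda(u^I)=0$, hence $\lambda=0$. The claim is proved.

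Let $\omega=du_1\wedge\ldots\wedge du_n$, and let $C$ be the Cartier operator on rational $n$-forms iterated $\log_pq$ times. It is nonzero, preserves regular forms, and satisfies $C(h^q\alpha)=hC(\alpha)$. Hence
$$\la a,b\ra=\bigl(C(ab\,\omega)/\omega\bigr)^q$$
is a nondegenerate $K^q$-bilinear form on $K$. If $a\in W^{t+1}$ and $b\in W^t$, the poles of $ab\,\omega$ are bounded by $(2t+1+2n)D\le qD$. So $C(ab\,\omega)\in H^0(Y,K_Y+D)$. By \eqref{span}, these sections are not all zero.

Suppose that two $\kappa$-embeddings $\sigma_1,\sigma_2:K\to\Omega$, considered as points of $Y(\Omega)$, have the same image under the map given by $|K_Y+D|$. Then there is $c\in\Omega^*$ such that $\sigma_2\la a,b\ra=c\,\sigma_1\la a,b\ra$ for all $a\in W^{t+1}$, $b\in W^t$. Consider the maps
$$\pi_j:\Omega\otimes_\kappa W^{t+1}\to\Omega\otimes_{\sigma_j,K^q}K,\qquad j=1,2.$$
By \eqref{span}, they are surjective already on $\Omega\otimes W^t$, and the kernel of $\pi_j$ is the orthogonal complement of $W^t$ with respect to $\sigma_j\la\ ,\ \ra$. So the two kernels coincide, and $\pi_2=\tau\circ\pi_1$ for an $\Omega$-linear isomorphism $\tau$. For $w\in W$ and $b\in\Omega\otimes W^t$ we have
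$$\tau(w\pi_1(b))=\pi_2(wb)=w\tau(\pi_1(b)).$$
Thus $\tau$ commutes with multiplication by $w$, hence with multiplication by $w^q$. The latter acts on the two spaces as the scalars $\sigma_1(w)^q$ and $\sigma_2(w)^q$. Since $W$ generates $K$, we get $\sigma_1=\sigma_2$.

We see that $K$ is a purely inseparable extension of the function field of the image of the adjoint map. The space $H^0(Y,K_Y+D)$ commutes with general reduction. The dimension of the geometric generic fibre of the adjoint map is preserved by general reduction, and so is the number of its points when it is finite. Hence in characteristic $0$ this fibre is a single point, and the map is birational.
\end{proof}

\section{Invariant fibrations}
From now on $k$ is any field of characteristic $0$. By a \emph{rationally connected field of dimension $n$} we mean the function field of a geometrically rationally connected variety of dimension $n$ over $k$. In such a field $k$ is algebraically closed, and any subfield containing $k$ is again rationally connected. We apply the classical method of termination of adjunction.

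\begin{theorem}\label{fibration}
Let $K$ be a rationally connected field of dimension $n\ge 1$, and let $G\subset\Aut(K/k)$ be a finite group. There exist a $G$-stable subfield $k\subset B\subset K$ of dimension less than $n$, and a $G$-stable $B$-subspace $V\subset K$ which generates the field $K$, such that $\dim_BV<7^n$.
\end{theorem}

\begin{proof}
Let $\Omega\supset k$ be an uncountable algebraically closed field. Fix a smooth projective model $Y_0$ of $K$ and a free rational curve $C$ on $(Y_0)_\Omega$. Then $K_{Y_0}\cdot C<0$, and $C$ intersects all effective divisors non-negatively. A nonzero finite-dimensional $k$-subspace $W\subset K$ defines a linear system $M_W$ on $Y_0$ without fixed components. Call the non-negative integer $M_W\cdot C$ the degree of $W$. Among the $G$-stable subspaces whose ratios of elements generate $K$, choose $W$ of minimal degree.

By equivariant resolution of singularities, there is a smooth projective model $Y\to Y_0$ on which $G$ acts biregularly and the subsheaf $L=W\cdot\calO_Y$ of $K$ is invertible. Let $\omega$ be the pull-back of a nonzero rational $n$-form on $Y/G$. Then
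$$W'=H^0(Y,K_Y+L)/\omega$$
is a $G$-stable subspace of $K$. The image of $K_Y+L$ on $Y_0$ is $K_{Y_0}+M_W$. So, if $W'\ne 0$, its degree is at most $(K_{Y_0}+M_W)\cdot C<M_W\cdot C$. By minimality, $|K_Y+L|$ does not define a birational map. By Theorem \ref{adjoint}, the map $\gamma$ attached to $(Y,L,W)$ over $\Omega$ is not generically finite.

The uniqueness in Corollary \ref{unique}(i) shows that $\gamma$ commutes with $G$ and with $\Aut(\Omega/k)$. Hence it is a $G$-equivariant rational map defined over $k$. Let $B\subset K$ be the function field of its image. The tautological subspace of $B\otimes_kW$ has codimension less than $7^n$. Since the elements of $W_x$ vanish at $x$, it lies in the kernel of the multiplication map $B\otimes_kW\to K$. We take for $V$ the image of this map.
\end{proof}

In particular, the kernel $N$ of the action of $G$ on $B$ acts on $V$ faithfully and $B$-linearly, the whole group $G$ acts on $V$ semilinearly, and $G/N$ acts faithfully on a rationally connected field of smaller dimension.

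\section{Essential dimension}
Let $E$ be the function field of a faithful linear representation of $G$ over $k$. Recall that $\ed_k(G)$ is the smallest transcendence degree over $k$ of a $G$-stable subfield of $E$ on which $G$ acts faithfully. Any extension of $k$ with a faithful action of $G$ contains a faithful $G$-stable subfield of transcendence degree at most $\ed_k(G)$ (see \cite[Theorem 3.1]{BR}).

In the next proof, Weil restrictions of generalized Severi--Brauer varieties are used as in \cite{KR}, and the denominator of the Todd class is used as in \cite{KZ}. For a central division algebra $D$ of degree $e$ and a divisor $m$ of $e$, we write $\mathrm{SB}_m(D)$ for the variety of right ideals of reduced dimension $m$. It is projective of dimension $m(e-m)$. It has a point over a field extension if and only if the index of $D$ over this extension divides $m$.

\begin{lemma}\label{extension}
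Let $N$ be a normal subgroup of a finite group $G$, and let $Q=G/N$ act on a rationally connected field $B$ of dimension $r$. Let $V$ be a $d$-dimensional $B$-vector space with a semilinear action of $G$, on which $N$ acts faithfully. Then
$$\ed_k(G)\le\ed_k(Q)+(r+1)2^rd+d^2.$$
\end{lemma}

\begin{proof}
Choose a $Q$-stable subfield $E_0\subset E^N$ of transcendence degree at most $\ed_k(Q)$ on which $Q$ acts faithfully. We may assume that it is algebraically closed in $E^N$. Put $F=E^G$ and $F_0=E_0^Q$. Then $F/F_0$ is a regular extension and $E^N=E_0\otimes_{F_0}F$.

Let $R=E_0\rtimes G$ be the skew group algebra. For a regular extension $F'/F_0$, the ring $E'=E_0\otimes_{F_0}F'$ is a field, and modules over $R_{F'}=R\otimes_{F_0}F'$ are the same as $E'$-vector spaces with a semilinear action of $G$. Over the algebraic closure $\bar F_0$, the algebra $R$ becomes the algebra of $|Q|\times|Q|$ matrices over $\bar F_0[N]$. So $R$ is a product of simple algebras $R_i$, and $R_i$ has degree $|Q|\theta_i$ over its center $Z_i$, where $\theta_i$ is the degree of an absolutely irreducible character of $N$. Put $z_i=[Z_i:F_0]$. The algebra $R_i\otimes_{F_0}F'$ is simple. Let $\iota_i(F')$ be its index and $S_i(F')$ its simple module. Then
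\begin{equation}\label{rank}
\dim_{E'}S_i(F')=z_i\theta_i\iota_i(F').
\end{equation}
The kernel of $N$ on $S_i(F')$ is the kernel of $N\to R_i^*$, so it does not depend on $F'$.

First take $F'=F$. Over the algebraic closure, the $R_F$-module $E$ corresponds to the regular representation of $N$. Hence its $i$-th isotypic component has dimension $z_i\theta_i^2$ over $E^N$, and \eqref{rank} gives
\begin{equation}\label{schur}
\iota_i(F)\le\theta_i.
\end{equation}

Next let $E_B$ be the field of fractions of $E_0\otimes_kB$, and take $F'=F_B:=E_B^Q$. Since $E_0\otimes_{F_0}F_B=E_B$, this is the function field of a smooth projective geometrically rationally connected variety $T$ of dimension $r$ over $F_0$. The space $V\otimes_BE_B$ is an $R_{F_B}$-module. Let $I$ be the set of indices $i$ such that $S_i(F_B)$ occurs in it, and put $b_i=\iota_i(F_B)$. Then $N$ embeds in $\prod_{i\in I}R_i^*$, and
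\begin{equation}\label{total}
\sum_{i\in I}z_i\theta_ib_i\le d.
\end{equation}

Let $D_i$ be the division algebra Brauer equivalent to $R_i$, and let $e_i$ be its degree. The Todd polynomial of degree $r$ becomes integral after multiplication by
$$t_r=\prod_{\ell\ \text{prime}}\ell^{\lfloor r/(\ell-1)\rfloor}$$
(see \cite[Lemma 1.7.3]{Hi}). Since $\chi(T,\calO_T)=1$, the Riemann--Roch theorem shows that $T$ has a zero-cycle of degree $t_r$. The variety $\mathrm{SB}_{b_i}(D_i)$ has a point over the function field of $T_{Z_i}$. By the Lang--Nishimura lemma, it has a point over the residue field of every closed point $y\in T_{Z_i}$. So $e_i$ divides $b_i\deg y$ for all $y$, and therefore $e_i$ divides $b_it_r$.

Write $D_i=\bigotimes_{\ell\mid e_i}D_{i\ell}$, where the degree $e_{i\ell}$ of $D_{i\ell}$ is a power of the prime $\ell$. The $\ell$-part of $t_r$ is at most $2^r$, and $t_r$ has at most $r$ prime divisors. The sum of the $\ell$-parts of $b_i$ over its prime divisors is at most $b_i$. Hence
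\begin{equation}\label{primes}
\sum_{\ell\mid e_i}e_{i\ell}\le 2^r(b_i+r)\le(r+1)2^rb_i.
\end{equation}

Let $m_{i\ell}$ be the index of $D_{i\ell}\otimes_{F_0}F$. By \eqref{schur}, $m_{i\ell}\le\theta_i$. The Weil restriction of $\mathrm{SB}_{m_{i\ell}}(D_{i\ell})$ from $Z_i$ to $F_0$ has dimension at most $z_i\theta_ie_{i\ell}$, and it has an $F$-point. Choose such a point for each $i\in I$ and each $\ell\mid e_i$. Let $F_1\subset F$ be the field generated over $F_0$ by their coordinates. Then $\iota_i(F_1)=\iota_i(F)$ for $i\in I$, and \eqref{total} and \eqref{primes} give
$$\trdeg_{F_0}F_1\le(r+1)2^rd.$$

Put $E_1=E_0F_1\subset E$ and $V_1=\bigoplus_{i\in I}S_i(F_1)$. The group $N$ acts faithfully on $V_1$. By \eqref{rank}, \eqref{schur} and \eqref{total},
$$\dim_{E_1}V_1\le\sum_{i\in I}z_i\theta_i^2\le d^2.$$
By Galois descent, $\Hom_{E_1}(V_1,E)$ is spanned over $E$ by the $F$-space $H$ of $G$-equivariant maps. So for each $g\in N$, $g\ne 1$, the maps $f\in H$ with $f\circ g=f$ form a proper subspace of $H$. Since $F$ is infinite, some $f\in H$ lies in none of these subspaces. The subfield of $E$ generated by $E_1$ and $f(V_1)$ is $G$-stable, and $G$ acts on it faithfully. Its transcendence degree over $E_1$ is at most $d^2$. This proves the lemma.
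\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We use induction on $n$. If $n=0$, the group is trivial. Otherwise take $B$ and $V$ from Theorem \ref{fibration}, and let $N$ be the kernel of the action on $B$. In Lemma \ref{extension} we have $r\le n-1$ and $d<7^n$, and $(r+1)2^r\le n2^{n-1}\le 7^{n-1}$. Applying the induction hypothesis to $G/N$, we get
$$\ed_k(G)\le\tfrac76\cdot 49^{n-1}+7^{2n-1}+49^n=\tfrac76\cdot 49^n.$$
\end{proof}

\begin{example}\label{extraspecial}
The following is a variant of Reichstein's example in \cite[\S 5]{Do}. Let $n\ge 2$. The dihedral group of order $8$ acts on $k^2$. The image of the product of $n-1$ copies of it in $\GL((k^2)^{\otimes(n-1)})$ is an extraspecial group $G$ of order $2^{2n-1}$. It acts faithfully on the cone of decomposable tensors, which is a rational variety of dimension $n$. So $G$ embeds in $\Cr_n(k)$. By the theorem of Karpenko and Merkurjev \cite[Theorem 4.1]{KM}, the essential dimension of a $2$-group over $k$ is equal to its representation dimension. Thus $\ed_k(G)=2^{n-1}$.
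\end{example}

\section{Faithful linear representations}
In this section $G$ is a finite group of automorphisms of a rationally connected field $K$ of dimension $n\ge 1$. We denote by $\Soc(G)$ the product of its minimal normal subgroups and by $\Phi(G)$ its Frattini subgroup.

\begin{lemma}\label{socle}
The group $\Soc(G)$ has a faithful character $\psi$ of degree at most $\frac76\cdot 7^n$ which takes values in $k$ and is invariant under conjugation by $G$.
\end{lemma}

\begin{proof}
Take $B$, $V$ and $N$ as in Theorem \ref{fibration}. The values of the character of $N$ on $V$ lie in $B$ and are algebraic over $k$, so they lie in $k$. Since $G$ acts on $V$ semilinearly and fixes $k$, this character is $G$-invariant. Write $\Soc(G)=(\Soc(G)\cap N)\times S'$, where $S'$ is a product of minimal normal subgroups of $G$. Then $S'$ embeds in $\Soc(G/N)$. We use the character of $V$ on the first factor and, if $S'\ne 1$, the character given by induction on $n$ on the second one. Their sum has degree at most $7^n+\frac76\cdot 7^{n-1}=\frac76\cdot 7^n$.
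\end{proof}

\begin{lemma}\label{frattini}
If $\Phi(G)=1$, then $\rdim_k(G)\le 2\cdot 49^n$.
\end{lemma}

\begin{proof}
Write $\Soc(G)=T\times S$, where $T$ is abelian and $S$ is a product of non-abelian simple groups. By a theorem of Gasch\"utz, an abelian normal subgroup meeting $\Phi(G)$ trivially has a complement (see \cite[III.4.4]{Hu}). So $G=T\rtimes H$. Let $R_T$ and $R_S$ be the quotients of $k[T]$ and $k[S]$ by the annihilators of a representation with character $\psi$. Since $\psi$ takes values in $k$, their dimensions are at most $\psi(1)$ and $\psi(1)^2$. Since $\psi$ is invariant, $G$ acts on $R_S$ by conjugation, and this action is faithful on $S$. We let $T$ act on $R_T$ by multiplication and $H$ by conjugation. This action of $G$ is faithful on $T$. Hence $R_T\oplus R_S$ is a faithful representation of $G$, of dimension at most $\psi(1)+\psi(1)^2\le 2\cdot 49^n$.
\end{proof}

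\begin{lemma}\label{nilpotent}
If $G$ is nilpotent, then $\rdim_k(G)\le\frac76\cdot 7^n+2n^34^n$.
\end{lemma}

\begin{proof}
Let $G_\ell$ be the Sylow $\ell$-subgroup of $G$. Its socle $Z_\ell$ is central, and $\Soc(G)=\prod Z_\ell$. Let $k'/k$ be a finite extension and $\alpha:Z_\ell\to k'^*$ a nontrivial homomorphism. Consider the irreducible representations of $G_\ell$ over $k'$ on which $Z_\ell$ acts by $\alpha^t$ for some $t$ prime to $\ell$. Let $\delta$ be the smallest of their dimensions. We claim that $\delta\le 4^n$, and that $\delta=1$ if $\ell>n+1$.

Since $k'$ contains the $\ell$-th roots of unity, all these dimensions are powers of $\ell$ (see \cite[\S 4]{KM}). So they are divisible by $\delta$. The $\alpha$-eigenspace of $K'=K\otimes_kk'$ is one-dimensional over $K'^{Z_\ell}$. A nonzero finite-dimensional $G_\ell$-stable $k'$-subspace of it generates an invertible sheaf $M$ on a suitable smooth projective equivariant model $Y$ of $K'^{Z_\ell}$. The sheaf $M$ is $G_\ell$-linearized, and $Z_\ell$ acts on the cohomology of $M^{\otimes t}$ by $\alpha^t$. Thus $P(t)=\chi(Y,M^{\otimes t})$ is a polynomial of degree at most $n$ such that $P(0)=1$ and $\delta$ divides $P(t)$ for all $t$ prime to $\ell$.

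Let $t_0<\ldots<t_n$ be the first $n+1$ positive integers prime to $\ell$. Express $P(0)$ through the values $P(t_i)$ by Lagrange interpolation. Each denominator $\prod_{j\ne i}|t_j-t_i|$ divides $(t_i-1)!\,(t_n-t_i)!$, hence divides $(t_n-1)!$. So $\delta$ divides $(t_n-1)!$. Since $t_n\le 2n+1$, we get $\delta\le\ell^{2n/(\ell-1)}\le 4^n$. If $\ell>n+1$, then $t_n=n+1$ and $\delta=1$. This proves the claim.

There are at most $n$ primes $\ell\le n+1$. For each of them the rank of $Z_\ell$ is at most $2n$, by \cite[Corollary 11]{KZ}. Apply the claim to a basis of the group of characters of $Z_\ell$, over the extension of $k$ generated by the $\ell$-th roots of unity, which has degree at most $n$. Restricting scalars and adding, we get a representation of $G$ over $k$ of dimension at most $2n^34^n$ which is faithful on all $Z_\ell$ with $\ell\le n+1$.

Now choose an irreducible constituent $\beta$ of $\psi$ from each Galois orbit, and let $k'$ be generated over $k$ by its values. Apply the claim to the nontrivial restrictions of $\beta$ to the groups $Z_\ell$ with $\ell>n+1$, and multiply the resulting one-dimensional representations. We get a homomorphism $G\to k'^*$, that is, a representation over $k$ whose dimension is the length of the orbit. The sum of these representations has dimension at most $\psi(1)$, and it is faithful on all $Z_\ell$ with $\ell>n+1$. Together with the previous one, it gives a faithful representation of $G$.
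\end{proof}

Let $J(m)$ be the constant in Jordan's theorem for $\GL_m(\bbC)$: every finite subgroup contains a normal abelian subgroup of index at most $J(m)$.

\begin{theorem}\label{rdim}
For any field $k$ of characteristic $0$ and any group $G$ as in Theorem \ref{main},
$$\rdim_k(G)\le J(2\cdot 49^n)\bigl(\tfrac76\cdot 7^n+2n^34^n\bigr).$$
In particular, $c_n(k)$ is finite.
\end{theorem}

\begin{proof}
The group $G/\Phi(G)$ has trivial Frattini subgroup and acts faithfully on $K^{\Phi(G)}$. By Lemma \ref{frattini}, it contains a normal abelian subgroup of index at most $J(2\cdot 49^n)$. The pre-image of this subgroup in $G$ is nilpotent, by another theorem of Gasch\"utz (see \cite[III.3.5]{Hu}). It remains to apply Lemma \ref{nilpotent} to the pre-image and to induce the representation to $G$.
\end{proof}

\begin{remark}
A subfield computing the essential dimension is unirational. So Theorem \ref{rdim} bounds $\rdim_k(G)$ in terms of $\ed_k(G)$ over every field of characteristic $0$. For fields with enough roots of unity, such a bound was deduced from the Jordan property of Cremona groups by Reichstein \cite{Re}.
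\end{remark}

\begin{remark}
Lemmas \ref{frattini} and \ref{nilpotent} give exponential bounds for $\rdim_k(G)$ when $G$ is nilpotent or has trivial Frattini subgroup. The bound in Theorem \ref{rdim} is much larger, and we have not proved that $c_n(k)$ itself grows only exponentially.
\end{remark}

\end{document}
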